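\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Short proofs of existence and uniqueness\\ for the supercooled Stefan problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Blore and Hambly gave a sharp condition for global existence of physical solutions to the one-dimensional supercooled Stefan problem with bounded, possibly non-integrable, initial data. We give a short, self-contained proof of their theorem. The physical jump rule is built into a monotone map, so its fixed points are automatically physical, and optional stopping does the rest. With the same set-up we show that every physical solution is minimal. This proves their uniqueness theorem without its continuity hypothesis.
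\end{abstract}

\section{Introduction}

Let $g:(0,\infty)\to[0,b]$ be measurable, where $0<b<\infty$, and let $B$ be a standard Brownian motion. We consider the particles $X_t=y+B_t$ under the $\sigma$-finite measure $m=g(y)\,dy\otimes\mathbb P$. We write $m[Z]$ for $\int Z\,dm$ and $m[Z;E]$ for $\int_E Z\,dm$. Optional stopping and the Markov property are always applied for fixed $y$ and then integrated.

A \emph{front} is a nondecreasing right-continuous function $f:[0,\infty)\to[0,\infty]$, with the convention $f_{0-}=0$. Its absorption time and its freezing times are
\[
\tau_f=\inf\{t\ge0:X_t\le f_t\},\qquad \theta_f(x)=\inf\{t\ge 0:f_t>x\},
\]
where $\inf\emptyset=\infty$. A (global) \emph{solution} of the supercooled Stefan problem is a finite front $\Lambda$ with
\begin{equation}\label{sol}
\Lambda_t=m(\tau_\Lambda\le t),\qquad t\ge0 .
\end{equation}
It is \emph{physical} if
\begin{equation}\label{phys}
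\Lambda_t-\Lambda_{t-}=\inf\bigl\{z>0:\ m(\tau_\Lambda\ge t,\ X_t\le\Lambda_{t-}+z)<z\bigr\},\qquad t\ge0,
\end{equation}
and \emph{minimal} if it lies below every solution. This is the problem studied in \cite{BH}. We have written the jump condition in its standard form, with left limits, as it is used in the proofs of \cite{BH} and stated in \cite{BFH}. For $\lambda>0$ put
\[
\hat g(\lambda)=\int_0^\infty g(x)e^{-\lambda x}dx,\qquad
A(\lambda)=\frac1\lambda\int_0^\infty(1-g(x))e^{-\lambda x}dx=\frac{1-\lambda\hat g(\lambda)}{\lambda^2}.
\]

\begin{theorem}\label{T1}
\textup{(i)} If $\limsup_{\lambda\downarrow0}A(\lambda)=\infty$, then a global physical solution exists.

\textup{(ii)} Suppose that some global solution, physical or not, has finitely many jumps, or more generally has $J:=\sum_{t\ge0}(\Lambda_t-\Lambda_{t-})^2<\infty$. Then $\lim_{\lambda\downarrow0}A(\lambda)=\infty$.
\end{theorem}

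\begin{theorem}\label{T2}
Every physical solution is minimal. In particular, there is at most one physical solution.
\end{theorem}

\subsection*{Previous results}

Theorem~\ref{T1} is the main theorem of Blore and Hambly \cite[Theorem 2.1]{BH}. They state (ii) for finitely many jumps and with a $\limsup$; the form above is in their proof. That proof, the only one we know, has four ingredients:
\begin{enumerate}
\item minimal solutions for the truncated data $g\mathbf 1_{[0,R]}$, obtained from Tarski's theorem as in \cite[Theorem 4.1]{LS2};
\item an exact Laplace transform identity with a sum over jumps, derived from It\^o's formula for a Poisson system of particles;
\item compactness in the Skorokhod $M_1$ topology, together with an adaptation of the continuity theorem \cite[Proposition 2.1]{CRS}, to let $R\to\infty$;
\item the theorem that minimal solutions are physical, imported from Ledger and S\o jmark \cite[Theorem 4.7]{LS2}. For data of finite mass and finite first moment, this was first proved by Cuchiero, Rigger and Svaluto-Ferro \cite[Theorem 6.5]{CRS}, using particle systems.
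\end{enumerate}

Physical solutions were introduced in \cite{DIRT}, and their uniqueness has been known under additional hypotheses. Delarue, Nadtochiy and Shkolnikov \cite{DNS} treat bounded densities that change monotonicity finitely often on compact sets. Ledger and S\o jmark \cite{LS1} treat weak feedback, and Mustapha and Shkolnikov \cite{MS} treat a class of oscillatory densities. Munoz \cite{Mu} shows, for integrable data, that short-time uniqueness implies global uniqueness. The second theorem of Blore and Hambly \cite[Theorem 3.1]{BH} gives uniqueness when the minimal solution is continuous on some interval $(0,\varepsilon)$.

\subsection*{What is new}

Our proof of Theorem~\ref{T1} (Sections 2 and 3) needs none of the four ingredients. The usual fixed-point map $f\mapsto m(\tau_f\le\cdot\,)$ encodes only \eqref{sol}, and leaves \eqref{phys} to be proved separately. We use a different monotone map, which encodes both. We let it act on fronts that may be infinite, so no approximation is needed.

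Theorem~\ref{T2} (Section 4) contains \cite[Theorem 3.1]{BH} and is, to our knowledge, new. Its proof uses no regularity theory for the front. It also applies to every finite initial measure (Remark~\ref{general}), which answers the uniqueness question recorded in \cite[Section 1.4]{CRS}.

Several ideas are borrowed. Tarski's theorem \cite{Ta} was applied to the usual map in \cite{LS2}. The exponential martingale comes from \cite{BH}, and the use of optional stopping to obstruct global continuous solutions comes from \cite{HLS}. Expressing absorbed mass through a running maximum is standard; see \cite{LS1,MS}. Barriers modified at their final time appear in a comparison lemma in \cite[Section 2]{BFH}. The convexity argument in Section 4 is the usual proof of Kato's inequality \cite{Ka}.

\section{A counting function}

For a nondecreasing function $f:[0,\infty)\to[0,\infty]$ and real $t,x\ge0$, define
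\begin{equation}\label{N}
N_f(t,x)=m\bigl(X_t\le x,\ \text{ or }\ X_s\le f_s\wedge x\text{ for some }s<t\bigr).
\end{equation}
This is the mass absorbed by a barrier that follows $f\wedge x$ before time $t$ and then moves to $x$.

\begin{lemma}\label{L1}
\textup{(a)} $N_f$ is nondecreasing in $f$. It is finite, continuous in $(t,x)$, and $b$-Lipschitz in $x$.

\textup{(b)} If $f$ is a front and $x\ge f_{t-}$, then $N_f(t,x)=m(\tau_f<t\text{ or }X_t\le x)$. In particular, $N_f(t,f_t)=m(\tau_f\le t)$ when $f_t<\infty$.

\textup{(c)} If $f$ is a front, then $m(X_{T\wedge\tau_f}\le x)=N_f(T\wedge\theta_f(x),x)$ for all $T,x\ge0$.
\end{lemma}

\begin{proof}
(a) Monotonicity is clear. Let $G(z)=\int_0^{z^+}g$, which is $b$-Lipschitz. Integrating first over $y$ gives $N_f(t,x)=\mathbb E\,G(M(t,x))$, where
\[
M(t,x)=\max\Bigl\{x-B_t,\ \sup_{s<t}\,\bigl((f_s\wedge x)-B_s\bigr)\Bigr\}.
\]
Let $t<t'$ and $\omega=\max_{t\le s\le t'}|B_s-B_t|$. On passing from $t$ to $t'$, the first entry changes by at most $\omega$, and each new term in the supremum is at most $x-B_t+\omega$. Hence $|M(t',x')-M(t,x)|\le|x'-x|+\omega$. Since $\mathbb E\,\omega\le2\sqrt{t'-t}$ and $N_f(0,0)=0$, (a) follows.

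(b) Write $\tau=\tau_f$. Since $X$ is continuous and $f$ is right-continuous,
\begin{equation}\label{path}
X_\tau\le f_\tau\quad\text{if }\tau<\infty,\qquad\qquad X_t\ge f_{t-}\ge0\quad\text{if }t\le\tau .
\end{equation}
If $x\ge f_{t-}$, then $f_s\wedge x=f_s$ for $s<t$, which gives the first formula. The second follows from it and \eqref{path}.

(c) Put $t=T\wedge\theta_f(x)$. Then $f_{t-}\le x$, so (b) and \eqref{path} give $N_f(t,x)=m(X_{t\wedge\tau}\le x)$. The positions $X_{t\wedge\tau}$ and $X_{T\wedge\tau}$ agree unless $t<T\wedge\tau$. In that case $t=\theta_f(x)$, and both positions exceed $x$, because $X_t>f_t\ge x$ and $X_{T\wedge\tau}\ge f_{(T\wedge\tau)-}>x$.
\end{proof}

A solution satisfies $m(\tau_\Lambda<t)=\Lambda_{t-}$. By (b), it is therefore physical if and only if
\begin{equation}\label{phys2}
\Lambda_t=\inf\{x>\Lambda_{t-}:N_\Lambda(t,x)<x\},\qquad t\ge 0.
\end{equation}

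\section{Proof of Theorem~\ref{T1}}

For any front, with absorption time $\tau$, the martingale $e^{-\lambda X_t-\lambda^2t/2}$ stopped at $\tau$ is bounded by $1$. Also $\tau<\infty$ almost everywhere, since Brownian motion hits $0$. Optional stopping gives
\begin{equation}\label{OS}
\hat g(\lambda)=m\bigl[e^{-\lambda X_{T\wedge\tau}-\lambda^2(T\wedge\tau)/2}\bigr],\qquad 0\le T\le\infty .
\end{equation}

\subsection*{Part (i)}

\emph{Step 1: a fixed point.} For nondecreasing $f:[0,\infty)\to[0,\infty]$ put
\[
\rho_f(t)=\inf\{x\ge0:N_f(t,x)<x\},\qquad (\Phi f)_t=\sup_{s\le t}\rho_f(s).
\]
The map $\Phi$ sends this class of functions into itself and preserves the pointwise order. Following Tarski, let $\Lambda$ be the pointwise supremum of all $f$ with $f\le\Phi f$. Monotonicity gives $\Lambda\le\Phi\Lambda$, hence $\Phi\Lambda\le\Phi(\Phi\Lambda)$, hence $\Phi\Lambda\le\Lambda$. So $\Lambda=\Phi\Lambda$. Writing $N=N_\Lambda$, we claim that
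\begin{equation}\label{fix}
\Lambda_t=\inf\{x\ge0:N(t,x)<x\},\qquad t\ge0 .
\end{equation}
Clearly $\Lambda_t\ge\rho_\Lambda(t)$. Conversely, let $0\le x<\Lambda_t$ and choose $s\le t$ with $x<\rho_\Lambda(s)$. Then $\Lambda_s\wedge x=x$, so the event \eqref{N} defining $N(s,x)$ is contained in the one defining $N(t,x)$. Thus $N(t,x)\ge N(s,x)\ge x$, which proves \eqref{fix}.

\medskip\noindent
\emph{Step 2: consequences of continuity.} If $N(t,x)<x$, then $N(t',x)<x$ for $t'$ near $t$, so $\Lambda_{t+}\le x$. By \eqref{fix}, $\Lambda$ is therefore right-continuous, and so it is a front. Write $\tau=\tau_\Lambda$. Continuity in $x$ and \eqref{fix} give
\begin{equation}\label{above}
N(t,x)\ge x\ \text{ for real }x\in[0,\Lambda_t],\qquad N(t,\Lambda_t)=\Lambda_t\ \text{ if }\Lambda_t<\infty .
\end{equation}

\noindent
\emph{Step 3: finiteness.} Suppose that $\Lambda_T=\infty$ for some finite $T$. For every $x\ge0$, the time $t=\theta_\Lambda(x)$ satisfies $t\le T$ and $x\le\Lambda_t$. Lemma~\ref{L1}(c) and \eqref{above} then give $m(X_{T\wedge\tau}\le x)\ge x$. By \eqref{OS},
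\[
e^{\lambda^2T/2}\,\hat g(\lambda)\ \ge\ m\bigl[e^{-\lambda X_{T\wedge\tau}}\bigr]
=\int_0^\infty\lambda e^{-\lambda x}\,m(X_{T\wedge\tau}\le x)\,dx\ \ge\ \frac1\lambda .
\]
Hence $A(\lambda)\le(1-e^{-\lambda^2T/2})/\lambda^2\le T/2$ for all $\lambda>0$, contrary to the hypothesis.

So $\Lambda$ is finite. By Lemma~\ref{L1}(b) and \eqref{above}, $m(\tau\le t)=N(t,\Lambda_t)=\Lambda_t$, so $\Lambda$ is a solution. By \eqref{above}, every $x$ in the set in \eqref{fix} exceeds $\Lambda_{t-}$. Thus \eqref{fix} gives \eqref{phys2}, and $\Lambda$ is physical. \qed

\subsection*{Part (ii)}

Write $\tau=\tau_\Lambda$ and $\theta=\theta_\Lambda$. For $0\le x<\Lambda_\infty:=\sup_t\Lambda_t$, put $\ell(x)=\Lambda_{\theta(x)-}$. The difference $x-\ell(x)$ equals $x-\Lambda_{t-}$ inside a jump interval $[\Lambda_{t-},\Lambda_t]$ and vanishes outside these intervals. Its integral is therefore $J/2$.

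By \eqref{sol}, the distribution of $\tau$ under $m$ is the image under $\theta$ of Lebesgue measure on $[0,\Lambda_\infty)$. Since $X_\tau\ge\Lambda_{\tau-}$, formula \eqref{OS} at infinite time gives
\[
\hat g(\lambda)\le\int_0^{\Lambda_\infty}e^{-\lambda\ell(x)-\lambda^2\theta(x)/2}\,dx .
\]
Fix $T<\infty$. We have $e^{-\lambda\ell(x)}\le e^{-\lambda x}+\lambda(x-\ell(x))$, and $\theta(x)\ge T$ for $x\ge\Lambda_T$. Hence
\[
\hat g(\lambda)\le\int_0^{\Lambda_T}e^{-\lambda x}dx+e^{-\lambda^2T/2}\int_{\Lambda_T}^\infty e^{-\lambda x}dx+\frac{\lambda J}2,
\]
which rearranges to
\[
A(\lambda)\ge e^{-\lambda\Lambda_T}\,\frac{1-e^{-\lambda^2T/2}}{\lambda^2}-\frac J2 .
\]
So $\liminf_{\lambda\downarrow0}A(\lambda)\ge(T-J)/2$, and $T$ is arbitrary. \qed

\section{Proof of Theorem~\ref{T2}}

We need one more property of the counting function: it solves the heat equation ahead of the front.

\begin{lemma}\label{L2}
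Let $f$ be a finite front and $\sigma=\tau_f$. On the open set $\{t>0,\ x>f_t\}$, the function $N_f$ is smooth and satisfies
\[
\partial_tN_f=\tfrac12\partial_{xx}N_f,\qquad
|\partial_tN_f(t,x)|\le\frac b{\sqrt t}+\frac{m(\sigma\le t)}{(x-f_t)^2}.
\]
\end{lemma}

\begin{proof}
Let $Q(t,z)=\mathbb P(B_t>z)$ for $t>0$, and $Q(t,z)=0$ for $t\le0$. On the given set, Lemma~\ref{L1}(b) and the strong Markov property yield
\begin{align*}
N_f(t,x)&=m(X_t\le x)+m(\sigma<t,\ X_t>x)\\
&=\int_0^\infty Q(t,y-x)g(y)\,dy+m\bigl[Q(t-\sigma,x-X_\sigma)\bigr].
\end{align*}
The first term is a smooth solution of the heat equation for $t>0$. For the second, note that $Q$ is a smooth solution on $\mathbb R\times(0,\infty)$, and that each of its derivatives is bounded on $\{z\ge\eta\}$ for any $\eta>0$. Given $x_0>f_{t_0}$, choose $t_1>t_0$ with $f_{t_1}<x_0$. Near $(t_0,x_0)$, only the event $\{\sigma\le t_1\}$ contributes. It has finite mass, and $X_\sigma\le f_{t_1}$ on it. So we may differentiate under the integral.

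Finally, for $t>0$ we have $\partial_tQ(t,z)=\frac z{2t}(2\pi t)^{-1/2}e^{-z^2/(2t)}$. Therefore $\int_{\mathbb R}|\partial_tQ|\,dz\le t^{-1/2}$ and $|\partial_tQ|\le z^{-2}$, which give the two terms of the bound.
\end{proof}

Let $\Lambda$ be a physical solution and $L$ any solution. Put $f=\Lambda\wedge L$, $\tau=\tau_\Lambda$ and $\sigma=\tau_f$. Then $\sigma\ge\tau$ and $\sigma\ge\tau_L$, so
\begin{equation}\label{super}
m(\sigma\le t)\le f_t .
\end{equation}
Set $v(t,x)=N_f(t,x)-x$. From \eqref{super}, Lemma~\ref{L1}(b) and $N_f\le N_\Lambda$, we get
\begin{equation}\label{bdry}
v(t,f_t)\le0,\qquad v(t,\Lambda_t)\le0 .
\end{equation}
Thus $v$ solves the heat equation in the gap between the two fronts, and $v^+$ vanishes on both sides of the gap.

Fix $T>0$ and let $a=\Lambda_T$. A level $x\in[0,a)$ enters the gap at time $s(x)=\theta_\Lambda(x)$. We follow it until time $r(x)=T\wedge\theta_f(x)$, and note that $s(x)\le r(x)$.

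\medskip\noindent
\emph{Step 1: the integral of $v^+$ does not increase across the gap.} We show that
\begin{equation}\label{kato}
\int_0^av^+(r(x),x)\,dx\le\int_0^av^+(s(x),x)\,dx .
\end{equation}
For $0<\delta<T$, choose a smooth convex $\beta$ with $(z-2\delta)^+\le\beta(z)\le(z-\delta)^+$, and let
\[
S=\{(t,x):\ \delta<t<T,\ f_t<x<\Lambda_t\}.
\]
If $\beta'(v)\neq0$ at $(t,x)\in S$, then $v(t,x)>\delta$, and so $x-f_t\ge\delta/b$ by \eqref{bdry} and Lemma~\ref{L1}(a). By Lemma~\ref{L2}, $\partial_t\beta(v)$ is therefore bounded on $S$, and we may integrate it in either order.

For fixed $t$, \eqref{bdry} shows that $\beta'(v)$ vanishes near both ends of $(f_t,\Lambda_t)$. Hence
\[
\int_{f_t}^{\Lambda_t}\partial_t\beta(v)\,dx=\frac12\int_{f_t}^{\Lambda_t}\beta'(v)\,v_{xx}\,dx
=-\frac12\int_{f_t}^{\Lambda_t}\beta''(v)\,v_x^2\,dx\le0 .
\]
Now fix $x\in[0,a)$, excluding the countably many values that $f$ takes on an interval of constancy. The section $\{t:(t,x)\in S\}$ is an interval, possibly empty, with endpoints $s(x)\vee\delta$ and $r(x)\vee\delta$. Since $v(\cdot,x)$ is continuous,
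\[
\int_0^a\Bigl(\beta\bigl(v(r(x)\vee\delta,x)\bigr)-\beta\bigl(v(s(x)\vee\delta,x)\bigr)\Bigr)dx=\iint_S\partial_t\beta(v)\le0 .
\]
Letting $\delta\downarrow0$ gives \eqref{kato} by bounded convergence.

\medskip\noindent
\emph{Step 2: use of physicality.} We have $N_\Lambda(t,x)\ge x$ for $\Lambda_{t-}\le x\le\Lambda_t$. This follows from \eqref{phys2} in the interior of the interval, and from Lemma~\ref{L1}(b) at its endpoints. Take $t=s(x)$ and use $N_\Lambda\ge N_f$. With Lemma~\ref{L1}(c), we obtain, for $0\le x<a$,
\begin{align*}
m(X_{T\wedge\tau}\le x)&=N_\Lambda(s(x),x)\ge x+v^+(s(x),x),\\
m(X_{T\wedge\sigma}\le x)&=N_f(r(x),x)\le x+v^+(r(x),x).
\end{align*}
Integrate over $[0,a)$ and apply \eqref{kato}. The stopped positions are nonnegative, so this gives
\begin{equation}\label{convex}
m\bigl[(a-X_{T\wedge\sigma})^+\bigr]\le m\bigl[(a-X_{T\wedge\tau})^+\bigr].
\end{equation}

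\noindent
\emph{Step 3: conclusion.} The event $E=\{\tau\le T\}$ has finite mass $a$. Outside $E$ we have $X_T>a$, so both integrands in \eqref{convex} vanish. On $E$ we have $0\le X_\tau\le a$. By \eqref{convex} and optional stopping,
\[
m\bigl[(a-X_{T\wedge\sigma})^+;E\bigr]\le m[a-X_\tau;E]=m[a-X_{T\wedge\sigma};E].
\]
These quantities are finite. It follows that $X_{T\wedge\sigma}\le a$ almost everywhere on $E$.

Let $t<T$. On $\{\tau\le t<\sigma\}$ we have $X_t>f_t$, hence $X_t>f_{t'}$ for some $t'\in(t,T)$. Given its past up to time $t$, the particle has positive probability of staying above $f_{t'}$ during $[t,t']$ and above $a$ during $[t',T]$. In that case $\sigma>T$ and $X_{T\wedge\sigma}>a$. We conclude that $m(\tau\le t<\sigma)=0$. By \eqref{super},
\[
\Lambda_t=m(\tau\le t)=m(\sigma\le t)\le f_t\le L_t .
\]
Since $T$ is arbitrary, $\Lambda\le L$. \qed

\medskip
The proof uses the two solutions only on $[0,T]$, so it applies equally to solutions defined on a bounded time interval.

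\begin{remark}\label{general}
Theorem~\ref{T2} also holds when $g(y)\,dy$ is replaced by any measure $\mu$ on $[0,\infty)$ of finite mass $\alpha$. In that case $N_f\le\alpha$. Boundedness of $g$ was otherwise used in Section 4 for three things, and each has a substitute.
\begin{enumerate}
\item \emph{The Lipschitz bound in $x$.} For $t\ge\delta$, the density of $X_t$ under $m$ is at most $\alpha/\sqrt\delta$. By Lemma~\ref{L1}(b), $N_f(t,\cdot)$ is Lipschitz on $[f_t,\infty)$ with this constant.
\item \emph{The term $b/\sqrt t$ in Lemma~\ref{L2}.} Since $|\partial_tQ|\le1/t$, it can be replaced by $\alpha/t$.
\item \emph{Continuity in $t$ for almost every $x$.} The indicator of the event in \eqref{N} is locally constant in $t$ wherever $X_t\ne x$. So $N_f(\cdot,x)$ is continuous on $[0,\infty)$ whenever $x$ is not an atom of $\mu$.
\end{enumerate}
The rest of the proof is unchanged.
\end{remark}

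\end{document}
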